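\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\simi}{sim}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\sms}{\mathrm{ss}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[The inner form of $\Sp_{2n}$ in arbitrary characteristic]{The local Langlands conjecture for the inner form of $\Sp_{2n}$ in arbitrary characteristic}
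\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Langlands conjecture for the non-split inner form of $\Sp_{2n}$ over every non-archimedean local field, including those of characteristic $2$. In positive characteristic this determines the image and the fibers of the parametrization of Genestier--Lafforgue and Gan--Harris--Sawin. The discrete $L$-packets satisfy a Jacquet--Langlands character identity and the formal degree conjecture. Their parametrization by $S$-groups is canonical up to a base point.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field and let $G'_n$ be the non-split inner form of $G_n=\Sp_{2n}$ over $F$. The local Langlands conjecture (LLC) asks for a finite-to-one map $\cL$ from the set $\Pi(G'_n)$ of irreducible smooth complex representations onto the set $\Phi(G'_n)$ of relevant $L$-parameters. Its fibers should admit bijections
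\begin{equation}\label{bij}
\Pi_\vp(G'_n)\longleftrightarrow \Irr(\cS_{\vp,\scn},\sgn).
\end{equation}
Here $\cS_{\vp,\scn}$ is the component group of the preimage in $\Spin_{2n+1}(\CC)$ of the centralizer of $\vp$, and $\sgn$ is the non-trivial character of the center of the spin group. Choiy \cite{Ch} proved this for $n=2$ and $F$ of characteristic $0$. Our purpose is to remove the hypothesis on the characteristic, and to do so for every $n$.

In characteristic $0$ the split group is treated by Arthur \cite{Ar13}; see also \cite{AG,HD}. The case of inner forms is announced in \cite[Chapter 9]{Ar13}, and Masuzawa \cite{Ma} has a transfer of discrete series for the similitude groups when $p>2$.

In characteristic $p$, the method of close fields \cite{De,Ka} has given the LLC for $\GSp_4$ when $p>2$ \cite{Ga15}, for split classical groups when $p$ is large \cite{GV}, and for inner forms of $\SL_n$ \cite{ABPS}. For every group, Genestier and Lafforgue \cite{GL} construct semisimple parameters, and Gan, Harris and Sawin \cite{GHS} refine them to $L$-parameters. These last two works do not determine the image or the fibers. We know of no earlier proof of \eqref{bij} in positive characteristic for any $n\ge2$.

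Our result is Theorem \ref{main}. It gives \eqref{bij} for all $F$, $n$ and $\vp$. For discrete $\vp$ it also gives the character identity with the split group, the formal degrees, and a characterization of \eqref{bij} up to a base point. Proposition \ref{mult} extends Choiy's restriction multiplicities for discrete series to every characteristic.

We first prove the $p$-adic statements that we need. The packets come from a comparison of Plancherel formulas, an idea of Shahidi \cite[\S9]{Sh}. We count them with Jacquet modules, in the manner of M\oe glin \cite{Mo} and Xu \cite{Xu}. Their internal structure comes from the action of Hecke operators on elliptic characters \cite{FS,HKW}, which Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} have used to study stability and endoscopy. We apply it while a Jordan block tends to infinity.

The passage to characteristic $p$ needs two estimates that are uniform in the field, even when $p=2$. The first bounds the level of a discrete series by its formal degree. The second prevents the elliptic norm of a character from concentrating on the singular set.

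Three things are not proved here. We do not single out a base point in a packet. We compute the multiplicities in restriction from the similitude group only for $n=2$. In positive characteristic we determine the endoscopic type of the unstable characters of a packet, in the sense of \eqref{eigen}, but we do not express them through Langlands--Shelstad transfer factors.

Section \ref{prelim} fixes notation and Section \ref{statement} states the theorem. Section \ref{padic} treats $p$-adic fields. Section \ref{close} proves the two estimates, and Section \ref{charp} treats positive characteristic. Section \ref{sp11} returns to $\Sp_{1,1}=G'_2$.

\section{Preliminaries}\label{prelim}

\subsection{Group structures}
Let $\FF_q$ be the residue field of $F$, of characteristic $p$. Let $D$ be the quaternion division algebra over $F$, with canonical involution $x\mapsto\bar x$. For $g\in M_n(D)$ put $g^\dagger=h\,{}^t\bar g\,h$, where $h$ is the antidiagonal matrix of ones. Then $G'_n$ is defined by $g^\dagger g=1$, and its similitude group $\widetilde G'_n$ by $g^\dagger g=\simi(g)\in F^\times$. We often drop $n$ and identify a group with its $F$-points.

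The Levi subgroups of $G'$ are the groups $\prod_i\GL_{m_i}(D)\times G'_{n_0}$. We write $\times$ and $\rtimes$ for normalized induction. An irreducible $2m$-dimensional representation $\psi$ of $W_F\times\SL_2(\CC)$ corresponds to an essentially square-integrable representation $\delta_\psi$ of $\GL_m(D)$ \cite{Ba,ABPS}.

Let $c(\gamma)$ be the reduced characteristic polynomial of an element $\gamma$ of $G$ or $G'$. We call $\gamma$ \emph{regular} if $c(\gamma)$ is separable. On the regular set the map $c$ is smooth, its fibers are the stable classes, and characters $\Theta_\pi$ are locally constant. A regular $\gamma$ is \emph{elliptic} if each eigenvalue is Galois conjugate to its inverse.

Let $\gamma\in G'$ be elliptic. Then $F[\gamma]=\prod_jE_j$, where $E_j$ is a separable quadratic extension of its $\dagger$-fixed field $E_j^0$. A stable conjugate of $\gamma$ has the form $g\gamma g^{-1}$ with $g\in\GL_n(D)$. Its \emph{relative position} is the class of $g^\dagger g$ in
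\[
\prod_j (E_j^0)^\times/N E_j^\times=\prod_j\ZZ/2\ZZ .
\]
Since $H^1(F,G')=1$, this group indexes the conjugacy classes in the stable class. Let $\gamma_j$ have relative position the $j$-th generator. For a class function $f$ on the elliptic set, put
\[
(\cT f)(\gamma)=f(\gamma)+\sum_j[E_j:F]\,f(\gamma_j).
\]
A character $\kappa$ of $\prod_j\ZZ/2\ZZ$ belongs to an endoscopic group $\Sp_{2n-2b}\times\SO_{2b}$, where $2b$ is the sum of the $[E_j:F]$ with $\kappa_j\ne1$. On functions which transform by $\kappa$, the operator $\cT$ is the scalar $2n+1-4b$.

\subsection{$L$-parameters and $S$-groups}
We view a parameter $\vp$ as an orthogonal representation of $W_F\times\SL_2(\CC)$ of dimension $2n+1$ and determinant $1$. It is discrete if it is a multiplicity-free sum of irreducible orthogonal representations. In general
\begin{equation}\label{decomp}
\vp=\vp_0\oplus\bigoplus_i(\psi_i\oplus\psi_i^\vee),
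\end{equation}
with $\vp_0$ discrete and $\psi_i$ irreducible. It lies in $\Phi(G')$ if every $\dim\psi_i$ is even.

For $\vp\in\Phi(G')$, let $2k+1$ be the number of odd-dimensional irreducible summands. Let $I_\vp$ be the set of classes of even-dimensional irreducible orthogonal summands, and let $A_\vp$ be the group of subsets of $I_\vp$. For $s\in A_\vp$ put $\vp_s=\bigoplus_{\psi\in s}\psi$. We identify $s$ with the element which is $-1$ on $\vp_s$ and $1$ on its orthogonal complement. The component group of the centralizer of $\vp$ is then $\cS_\vp=A_\vp\times(\ZZ/2\ZZ)^{2k}$.

\begin{lm}\label{Sgroup}
The set $\Irr(\cS_{\vp,\scn},\sgn)$ is a torsor under the character group $\widehat A_\vp$. Its members have dimension $2^k$.
\end{lm}

\begin{proof}
Cocharacters of the centralizer lift to the spin group, because each $\dim\psi_i$ is even. Hence $\cS_{\vp,\scn}$ is an extension of $\cS_\vp$ by $\{\pm1\}$. The lifts of two commuting involutions have commutator $(-1)^d$, where $d$ is the dimension of their common $(-1)$-eigenspace. The radical of this pairing is $A_\vp$, and the Stone--von Neumann theorem applies.
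\end{proof}

\subsection{Raising a Jordan block}
Let $S_a$ be the $a$-dimensional irreducible representation of $\SL_2(\CC)$. The semisimplification of $\rho\boxtimes S_a$ is
\[
(\rho\boxtimes S_a)^\sms=\rho|\cdot|^{(a-1)/2}\oplus\dots\oplus\rho|\cdot|^{(1-a)/2}.
\]
Suppose that all irreducible summands of $\vp$ are orthogonal. A \emph{raising} $\vp\to\vp^+$ replaces one summand $\rho\boxtimes S_a$ as follows.
\begin{itemize}
\item If $\dim\rho$ is even and $\rho\boxtimes S_{a+2}\not\subset\vp$, replace it by $\rho\boxtimes S_{a+2}$. Put $\nu=\rho|\cdot|^{(a+1)/2}$.
\item If $\dim\rho$ is odd and $\rho\boxtimes S_{a+2},\rho\boxtimes S_{a+4}\not\subset\vp$, replace it by $\rho\boxtimes S_{a+4}$. Put $\nu=\rho|\cdot|^{(a+2)/2}\boxtimes S_2$.
\end{itemize}
The representation $\tau=\delta_\nu$ attached to the raising is cuspidal and non-unitary. We have $(\vp^+)^\sms=(\vp\oplus\nu\oplus\nu^\vee)^\sms$. If $\vp$ is discrete, then so is $\vp^+$, and $A_{\vp^+}=A_\vp$.

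\begin{lm}\label{jordan}
Let $\vp$ be as above and let $\vp'$ be a tempered parameter of the same dimension. Suppose that, for every iterated raising $\vp^+$ of $\vp$, the virtual representation $(\vp'+\vp^+-\vp)^\sms$ is the semisimplification of a tempered parameter. Then $\vp'=\vp$.
\end{lm}

\begin{proof}
The multiplicity of $\rho\boxtimes S_a$ in a tempered parameter is the multiplicity of $\rho|\cdot|^{(a-1)/2}$ in its semisimplification minus that of $\rho|\cdot|^{(a+1)/2}$. So $\vp'+\vp^+-\vp$ is effective. By raising the largest blocks first, we can make $\vp^+$ disjoint from $\vp$. Then $\vp\subset\vp'$.
\end{proof}

\section{LLC for $G'_n$}\label{statement}

\subsection{Construction of $L$-packets}\label{constr}
We will attach a discrete parameter to each discrete series. Given this, let $\vp$ be tempered as in \eqref{decomp}. Define $\Pi_\vp=\Pi_\vp(G')$ to be the set of constituents of
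\begin{equation}\label{induced}
\delta_{\psi_1}\times\delta_{\psi_2}\times\dots\rtimes\pi_0,\qquad \pi_0\in\Pi_{\vp_0}.
\end{equation}
The other packets are defined by the Langlands classification.

For the split group and discrete $\vp$, we write $\Pi_\vp(G)$ for Arthur's packet if $\operatorname{char}F=0$. If $\operatorname{char}F=p$, it denotes the set of discrete series with Genestier--Lafforgue parameter $\vp^\sms$.

\subsection{Internal structure of $L$-packets}
Formal degrees $d(\pi)$ refer to the Haar measure of \cite{HII}. Measures and $\gamma$-factors are taken with an additive character of conductor zero. Let $e(G')$ be the Kottwitz sign.

\begin{thm}\label{main}
Let $F$ be any non-archimedean local field and let $n\geq1$. There is a surjective, finite-to-one map $\cL:\Pi(G'_n)\to\Phi(G'_n)$ with a bijection \eqref{bij} for every $\vp$. A representation is discrete, or tempered, if and only if its parameter is. If $\operatorname{char}F>0$, then $\cL(\pi)^\sms$ is the Genestier--Lafforgue parameter of $\pi$.

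For discrete $\vp$ the following hold.
\begin{enumerate}
\item[(i)] If $\gamma\in G$ and $\gamma'\in G'$ are regular and $c(\gamma)=c(\gamma')$, then
\[
\sum_{\pi\in\Pi_\vp(G)}\Theta_\pi(\gamma)=e(G')\,2^k\sum_{\pi\in\Pi_\vp(G')}\Theta_\pi(\gamma').
\]
\item[(ii)] Each $\pi\in\Pi_\vp$ has formal degree $2^k|\cS_\vp|^{-1}|\gamma(0,\Ad\vp)|$.
\item[(iii)] For a raising $\vp\to\vp^+$ and $\pi\in\Pi_\vp$, exactly one member $\pi^+$ of $\Pi_{\vp^+}$ is a subquotient of $\tau\rtimes\pi$. The map $\pi\mapsto\pi^+$ is bijective.
\item[(iv)] There is a unique family of simply transitive actions of $\widehat A_\vp$ on $\Pi_\vp$, for all $n$ and all discrete $\vp$, which commute with the maps $\pi\mapsto\pi^+$ and satisfy
\begin{equation}\label{eigen}
\cT\Theta^s=(2n+1-2\dim\vp_s)\,\Theta^s,\qquad \Theta^s=\sum_{\chi\in\widehat A_\vp}\chi(s)\Theta_{\chi\cdot\pi},
\end{equation}
for all $s\in A_\vp$ and $\pi\in\Pi_\vp$.
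\item[(v)] Conjugation by $g\in\widetilde G'$ acts on $\Pi_\vp$ as the character $s\mapsto(\det\vp_s)(\simi g)$.
\end{enumerate}
\end{thm}

By (iv) and Lemma \ref{Sgroup}, both sides of \eqref{bij} are $\widehat A_\vp$-torsors when $\vp$ is discrete. An equivariant bijection is therefore fixed by one value. Part (v) says which members occur together in a restriction from $\widetilde G'$.

\section{Proof of Theorem \ref{main} for $p$-adic fields}\label{padic}

\subsection{Results on quasi-split groups}\label{inputs}
In this section $\operatorname{char}F=0$. We use the following facts.

\smallskip
(A) \cite[Theorems 1.5.1 and 2.2.1, \S8.4]{Ar13}, \cite{Mo}. For a quasi-split symplectic or even special orthogonal group, the sums over the discrete packets form a basis of the stable elliptic virtual characters. The packets satisfy the endoscopic character identities, and $|\Pi_\vp(G)|=|\cS_\vp|$.

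A discrete orthogonal representation $\vp$ of even dimension gives one packet, stable under the outer automorphism $\theta$, if it has an odd-dimensional summand. Otherwise it gives two packets, which $\theta$ exchanges. In all cases $\Theta_\vp$ denotes the sum over a packet attached to $\vp$.

\smallskip
(B) \cite{BP}, \cite[Proposition 2.3.1]{Ar13}. Let $\vp$ be discrete and $\pi\in\Pi_\vp(G)$. Then $d(\pi)=d(\vp):=|\cS_\vp|^{-1}|\gamma(0,\Ad\vp)|$. If $\delta$ is a discrete series of a general linear group with parameter $\psi$, then, up to a constant independent of $\pi$,
\begin{equation}\label{mu}
\mu(\delta|\cdot|^z\otimes\pi)=g_\vp(\psi,z)\,\gamma(2z,\wedge^2\psi)\,\gamma(-2z,\wedge^2\psi^\vee),
\end{equation}
where $g_\vp(\psi,z)=\gamma(z,\psi\otimes\vp)\gamma(-z,\psi^\vee\otimes\vp)$.

\smallskip
(C) \cite{Mo,Xu}. Let $\rho$ be unitary and $x>0$. The $\rho|\cdot|^x$-part of the Jacquet module of $\Theta_\vp$ vanishes unless $\rho\boxtimes S_{2x+1}\subset\vp$. In that case it is the sum over the tempered packet of the parameter $\vp^-$ in which $S_{2x+1}$ is replaced by $S_{2x-1}$. For orthogonal groups the constituents are taken up to $\theta$.

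Jacquet modules preserve stability. So by (A), this part is one of the $\Theta_{\vp^-}$ if $\vp^-$ is discrete, and it vanishes on elliptic elements otherwise.

\smallskip
(D) \cite[Proposition 3.5, Theorems 6.1 and 6.2]{Ar96}. Transfer identifies the space of elliptic tempered virtual characters of $G'$ with an orthogonal sum over the elliptic endoscopic data $H$. The summand for $H$ consists of the stable elliptic virtual characters which transform like the transfer factor under automorphisms of the datum. On it, transfer scales the elliptic norm by a constant which is the same for $G$ and $G'$.

\subsection{Elliptic characters}
Consider parameters $\vp=\vp_1\oplus\vp_2$ in which each $\vp_i$ is a multiplicity-free sum of irreducible orthogonal representations, and all summands of $\vp_2$ have even dimension. Put $\eta=\det\vp_2$. Let $\Theta(\vp_1,\vp_2)$ be $e(G')$ times the transfer to $G'$ of the character $\Theta_{\vp_1\otimes\eta}\otimes\Theta_{\vp_2}$ of $H=\Sp_{2n-2b}\times\SO^\eta_{2b}$.

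When $\vp_2\neq0$ this is defined up to a scalar of modulus one. We write $\doteq$ for equality up to such a scalar. For discrete $\vp$ and $s\in A_\vp$, put $\Theta_{\vp,s}=\Theta(\vp-\vp_s,\vp_s)$. For a cuspidal $\tau$, let $\tau\otimes J_\tau\pi$ be the $\tau$-part of the semisimplified Jacquet module of $\pi$.

\begin{lm}\label{basis}
\begin{enumerate}
\item[(a)] The $\Theta(\vp_1,\vp_2)$ form an orthogonal basis of the elliptic virtual characters of $G'$. For discrete $\vp$ we have $\|\Theta_{\vp,s}\|^2=|\cS_\vp|$.
\item[(b)] If a raising of $\vp$ turns $(\vp_1,\vp_2)$ into $(\vp_1^+,\vp_2^+)$, then
\[
J_\tau\Theta(\vp_1^+,\vp_2^+)\doteq\Theta(\vp_1,\vp_2),\qquad J_\tau\Theta(\vp_1,\vp_2)=0.
\]
\item[(c)] Let $\vp=\vp_0\oplus\psi\oplus\psi'$ be discrete, with $\psi=\rho\boxtimes S_a$, $\psi'=\rho\boxtimes S_{a+2}$ and $\dim\rho$ even. Let $\tau$ have parameter $\rho|\cdot|^{(a+1)/2}$. Then $J_\tau\Theta_{\vp,\emptyset}\doteq\delta_\psi\rtimes\Theta_{\vp_0,\emptyset}$, and $J_\tau$ kills this character. If $s$ contains both or neither of $\psi,\psi'$, then $J_\tau\Theta_{\vp,s}$ vanishes on elliptic elements.
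\end{enumerate}
\end{lm}

\begin{proof}
(a) For $b>0$ the datum $H$ has one non-trivial outer automorphism, namely $\theta$. It preserves the transfer factor for $G$. In the Clifford algebra, the semisimple element of the datum lifts to $e_1\cdots e_{2b}$, and $\theta$ is induced by $e_1e_{2b+1}$. These two elements anticommute. By the normalization of transfer factors in \cite[\S5.3]{Kal}, $\theta$ therefore multiplies the transfer factor for $G'$ by $\sgn(-1)=-1$. The basis now comes from (A) and (D).

For $s\ne\emptyset$, the invariant and anti-invariant parts of $\Theta_{\vp_s}$ have the same norm. So, for every $s$, the character $\Theta_{\vp,s}$ has the same norm as the corresponding transfer to $G$. That transfer is a signed sum over $\Pi_\vp(G)$.

(b), (c) Casselman's character formula shows that transfer commutes with Jacquet modules; see \cite[Theorem 5.6]{Hi} and \cite[Appendix C]{Xu}. Along $\GL_m(D)\times G'_{n-2m}$ one gets a sum over $m_1+m_2=2m$. In each term one takes Jacquet modules along $\GL_{m_1}$ and $\GL_{m_2}$ in the two factors of $H$ and twists the first by $\eta$. One then induces to $\GL_{2m}$ and transfers.

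By (C), the only term with the cuspidal support of $\tau$ is the one in which the factor containing the raised block is lowered. When $\dim\rho$ is odd, the exponent $(a+1)/2$ cannot come first in either factor. This excludes the mixed term and shows that the $\GL_{2m}$-part is essentially square-integrable. All the assertions now follow from (C).
\end{proof}

\subsection{Construction of discrete $L$-packets}
For discrete $\vp$, let $\Pi_\vp$ be the set of representations occurring in $\Theta_{\vp,\emptyset}$.

\begin{pro}\label{packets}
The sets $\Pi_\vp$ partition the discrete series of $G'$. A member $\pi$ of $\Pi_\vp$ has coefficient $d(\pi)/d(\vp)>0$ in $\Theta_{\vp,\emptyset}$. Up to a constant, $\mu(\delta_\psi|\cdot|^z\otimes\pi)$ is given by \eqref{mu}.
\end{pro}

\begin{proof}
We first note that the divisors of the functions $g_\vp(\rho\boxtimes S_2,z)$ determine $\vp^\sms$. Let $Z$ be the divisor of poles of $L(z,\rho\otimes\vp^\sms)$, and let $U$ be translation by $1$. Since $\vp$ is self-dual, the divisor in question is
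\[
(U^{1/2}+U^{-1/2})(2-U-U^{-1})Z .
\]
This determines $Z$, which is supported in a vertical strip.

Let $f$ on $G$ be a stable transfer of $f'$ on $G'$. Then $f'(1)=e(G')f(1)$ by \cite[Proposition 2]{Ko}. By (B), the Plancherel formula \cite{Wa} expresses $f(1)$ through characters induced from stable sums. Each of these vanishes on $f$ or transfers to $G'$. This gives a second spectral expansion of $f'(1)$. By the trace Paley--Wiener theorem, it agrees with the Plancherel formula of $G'$ term by term in Arthur's basis of induced elliptic characters \cite{Ar93}.

Fix an elliptic element $\sigma$ of that basis for $G'_n$, and let $a_\vp$ be its coefficient in $\Theta_{\vp,\emptyset}$. Transferring a pseudo-coefficient of $\sigma$ shows that only finitely many $a_\vp$ are non-zero. The comparison shows that $\sum a_\vp d(\vp)$ equals $d(\sigma)$ if $\sigma$ is a discrete series.

Now apply the comparison to larger groups, at the Levi subgroup $\prod_i\GL_{m_i}(D)\times G'_n$. The $\mu$-function is a product over roots. The factors coming from general linear groups agree on the two sides up to constants \cite{AP}. Cancelling them gives
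\begin{equation}\label{planch}
\sum_\vp a_\vp d(\vp)\prod_i g_\vp(\psi_i,z_i)=C\prod_i g_\sigma(\psi_i,z_i).
\end{equation}
If $\sigma$ is a discrete series, then $C$ is a non-zero constant and $g_\sigma$ is defined from the $\mu$-function of $\sigma$ by \eqref{mu}. Otherwise the right side is zero.

Choose the list $(\psi_i)$ so that the finitely many products on the left are pairwise non-proportional. Repeat the list $N$ times with new variables. High tensor powers of pairwise non-proportional vectors are linearly independent. Hence all $a_\vp$ vanish if $\sigma$ is not a discrete series, and exactly one is non-zero if it is. The formula for $\mu$ is then \eqref{planch} with one factor.
\end{proof}

Section \ref{constr} now defines $\cL$. The $\mu$-function is multiplicative under parabolic induction. So by the first paragraph of the proof, a subquotient $\pi$ of $\delta_\nu\rtimes\sigma$ satisfies
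\begin{equation}\label{infl}
\cL(\pi)^\sms=(\cL(\sigma)\oplus\nu\oplus\nu^\vee)^\sms .
\end{equation}
For $\pi_0\in\Pi_{\vp_0}$ and self-dual $\psi$, the function \eqref{mu} vanishes at $z=0$ exactly when $\psi$ is symplectic or occurs in $\vp_0$. For the remaining self-dual $\psi$, Harish-Chandra's theory shows that $\delta_\psi\rtimes\pi_0$ is a sum of two inequivalent representations.

\begin{pro}\label{size}
For discrete $\vp$, the $\Theta_{\vp,s}$ with $s\in A_\vp$ form a basis of the span $\CC[\Pi_\vp]$. In particular $|\Pi_\vp|=|A_\vp|$. Theorem \ref{main}(iii) holds, and $J_\tau\pi^+=\pi$.
\end{pro}

\begin{proof}
Let $\sigma$ occur in $\Theta(\vp_1,\vp_2)$. By Lemma \ref{basis}(b), for each iterated raising, $\sigma$ occurs in an iterated Jacquet module of a tempered representation. Then \eqref{infl} and Lemma \ref{jordan} give $\cL(\sigma)=\vp_1\oplus\vp_2$. Lemma \ref{basis}(a) now gives the first assertion.

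We recall a standard fact on Jacquet modules. Suppose that $\pi'$ is irreducible, $J_\tau\pi'\ne0$ and $J_\tau^2\pi'=0$. Then $\pi'\subset\tau\rtimes\sigma$ for an irreducible $\sigma$ with $J_\tau\sigma=0$. Since $\tau$ is not unitary, the geometric lemma gives $J_\tau(\tau\rtimes\sigma)=\sigma$. Hence $J_\tau\pi'=\sigma$, and $\pi'$ is the only subquotient of $\tau\rtimes\sigma$ not killed by $J_\tau$.

The coefficients of $\Theta_{\vp^+,\emptyset}$ are positive, so $J_\tau^2$ kills every member of $\Pi_{\vp^+}$. Also $J_\tau:\CC[\Pi_{\vp^+}]\to\CC[\Pi_\vp]$ is an isomorphism, by Lemma \ref{basis}(b). The remaining assertions follow.
\end{proof}

\subsection{Internal structure}
For $\psi\in I_\vp$, let $\ve_\psi$ be the unitary involution of $\CC[\Pi_\vp]$ which multiplies $\Theta_{\vp,s}$ by $-1$ if $\psi\in s$ and by $1$ otherwise. These operators define the regular representation of $\widehat A_\vp$. They commute with the maps $\pi\mapsto\pi^+$. On $\CC[\Pi_\vp]$ we have
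\begin{equation}\label{Teps}
\cT=2n+1+\sum_{\psi\in I_\vp}(\dim\psi)(\ve_\psi-1).
\end{equation}
We will show that each $\ve_\psi$ permutes $\Pi_\vp$.

Fix $\overline{\mathbb Q}_\ell\simeq\CC$. We use the following results.
\begin{itemize}
\item Hecke functors $T_V$, for representations $V$ of $\widehat G=\SO_{2n+1}$, act on sheaves on $\mathrm{Bun}_{G'}$. They preserve compactness and admissibility of stalks. The action extends to perfect complexes on the stack $Z^1/\widehat G$ of parameters \cite[IX.2, X.1]{FS}.
\item The resulting semisimple parameters are compatible with parabolic induction \cite[IX.7]{FS}. They are the usual ones for $\GL_m(D)$ \cite[Theorem 6.6.1]{HKW}.
\item On elliptic characters of the open stratum, $T_V$ acts on the $\kappa$-part by $\operatorname{tr}(\kappa\mid V)$ \cite[Theorem 6.5.2]{HKW}. Thus the standard representation acts by $\cT$.
\end{itemize}

\begin{lm}\label{top}
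If $\psi=\rho\boxtimes S_a\in I_\vp$ is the largest block of $\vp$ attached to $\rho$, then $\ve_\psi$ permutes $\Pi_\vp$.
\end{lm}

\begin{proof}
Let $\sigma$ be an irreducible representation of $G'$ with Fargues--Scholze parameter $\lambda$, and let $H_\lambda$ be the centralizer of $\lambda$. Extend $\sigma$ by zero to $\mathrm{Bun}_{G'}$. Let $\mathcal C$ be the thick subcategory generated by the $T_V\sigma$.

Each object of $\mathcal C$ is killed by a power of the maximal ideal of $\lambda$ in $\mathcal O(Z^1)^{\widehat G}$. By Luna's slice theorem, over an \'etale neighborhood of this point the map $Z^1/\widehat G\to B\widehat G$ factors through $BH_\lambda$. \'Etale localization at the point does not change $\mathcal C$. So the action of $\mathrm{Rep}(\widehat G)$ on $\mathcal C$ extends to an action $W\mapsto T_W$ of $\mathrm{Rep}(H_\lambda)$.

Consider the Euler form $\sum(-1)^i\dim\operatorname{Ext}^i$ on $\mathcal C$. The non-open strata contribute zero, since their groups have non-compact center. By \cite{SS}, the form is therefore the elliptic inner product of the restrictions to the open stratum. It follows that the representation ring $R(H_\lambda)$ acts on the resulting space of elliptic characters, with $T_{W^\vee}$ adjoint to $T_W$. In particular, one-dimensional $W$ act by isometries.

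The ring $R(H_\lambda)$ is finite over $R(\widehat G)$, which acts through evaluation at elements of order at most two. Hence each $T_W$ is diagonalizable and normal, with eigenvalues $\operatorname{tr}(x\mid W)$ where $x^2=1$. This gives $\|T_W\|\le\dim W$.

Now $d=\dim\rho$ is even, since $\psi$ is orthogonal of even dimension. Let $\pi\in\Pi_\vp$, raise $\psi$ $N$ times, and take for $\sigma$ the resulting representation. Then $\lambda$ is the sum of the parameter of $\pi$ and $2N$ distinct twists $\rho|\cdot|^{\pm x}$. All but boundedly many of these twists have multiplicity one. So the standard representation of $H_\lambda$ is
\[
V_0\oplus\bigoplus_jL_j^{\oplus d},
\]
with at most $2N$ characters $L_j$, and with $\dim V_0$ bounded independently of $N$.

Each $T_{L_j}\sigma$ is a virtual character of norm one. Its orthogonal projection to the span of the raised packet is therefore $0$ or a member up to sign. Identify the raised packet with $\Pi_\vp$. By \eqref{Teps} we have $\cT\sigma=2dN\ve_\psi\pi+O(1)$. Divide by $2dN$ and let $N\to\infty$. We find that $\ve_\psi\pi$ lies in the convex hull of $\pm\Pi_\vp$. It has norm one, so it is a vertex. The sign is $+$, because $\ve_\psi$ fixes $\Theta_{\vp,\emptyset}$, whose coefficients are positive.
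\end{proof}

\begin{lm}\label{all}
Every $\ve_\psi$ permutes $\Pi_\vp$.
\end{lm}

\begin{proof}
We use descending induction on the blocks attached to $\rho$. Let $\psi=\rho\boxtimes S_a$, let $\psi'$ be the next larger block, and assume that $\ve_{\psi'}$ is a permutation. By Proposition \ref{size} we may lower $\psi'$ to $\rho\boxtimes S_{a+2}$. We are then in the situation of Lemma \ref{basis}(c).

For $\pi_0\in\Pi_{\vp_0}$, the representation $\delta_\psi\rtimes\pi_0$ has two constituents. By the fact recalled in Proposition \ref{size}, $J_\tau$ maps a subset $B\subset\Pi_\vp$ bijectively onto the set of all these constituents, and kills the other members. Thus $|B|=|A_\vp|/2$, and $B$ is divided into pairs. Let $P$ be the span of the differences of the pairs.

The differences of the two constituents are linearly independent on the elliptic set \cite{Ar93}. So Lemma \ref{basis}(c) shows that $P$ is orthogonal to $\Theta_{\vp,s}$ when $s$ contains both or neither of $\psi,\psi'$. Hence $P$ is a half-dimensional subspace of the $(-1)$-eigenspace $E$ of $\ve_\psi\ve_{\psi'}$.

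For $s\in A_{\vp_0}$, Lemma \ref{basis}(b) gives $u_s$ of modulus one such that $J_\tau$ kills
\[
\Theta_{\vp,s\cup\{\psi\}}-u_s\Theta_{\vp,s\cup\{\psi'\}}.
\]
These vectors span a subspace $P'$ of $\CC[\Pi_\vp\smallsetminus B]$. By dimension, $E=P\oplus P'$ orthogonally. The $\Theta_{\vp,s}$ have equal norms, so $\ve_{\psi'}$ exchanges $P'$ with its orthogonal complement $P$.

It follows that $\ve_{\psi'}B=\Pi_\vp\smallsetminus B$. So $E$ is spanned by the differences of disjoint pairs which cover $\Pi_\vp$. Therefore $\ve_\psi\ve_{\psi'}$ is the permutation which swaps the members of each pair.
\end{proof}

\subsection{End of the proof}
The group $\widehat A_\vp$ permutes $\Pi_\vp$, and the permutation representation is regular. So the action is simply transitive, and $\Theta_{\vp,s}$ is a multiple of $\Theta^s$. This gives \eqref{eigen}. The coefficients of $\Theta_{\vp,\emptyset}$ are equal and positive, and their squares sum to $2^{2k}|A_\vp|$. So they equal $2^k$, which gives (i) and (ii).

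For uniqueness in (iv), raise $\vp$ until the numbers $\dim\vp_s$ are distinct. The $\Theta^s$ are non-zero on the elliptic set, so \eqref{eigen} determines the lines $\CC\Theta^s$. These lines determine the action.

Conjugation by $g\in\widetilde G'$ changes the relative position by the class of $\simi g$. It therefore multiplies a transfer from $\Sp\times\SO^\eta$ by $\eta(\simi g)$. This gives (v).

Finally consider \eqref{induced}. The vanishing criterion for \eqref{mu} shows that its $R$-group is $(\ZZ/2\ZZ)^{I_\vp\smallsetminus I_{\vp_0}}$, generated by sign changes in distinct general linear factors (compare \cite{Ha}). The sign changes have commuting representatives, which act on different tensor factors of the inducing representation. So the cocycle of \cite[\S2]{Ar93} is trivial. Thus \eqref{induced} has $|A_\vp|/|A_{\vp_0}|$ inequivalent constituents, and $|\Pi_\vp|=|A_\vp|$. Passing to Langlands quotients changes neither number. Lemma \ref{Sgroup} gives \eqref{bij}. \qed

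\section{Close fields}\label{close}

\subsection{The isomorphisms of Deligne and Kazhdan}\label{DK}
From now on $F=\FF_q((t))$, with ring of integers $O$. Put $R=W(\FF_q)[t]$ and $O_r=R/(t^r-p)$. The fraction field $F_r$ of $O_r$ is a $p$-adic field with uniformizer $t$, and $O_r/t^r=O/t^r$.

Let $\mathcal D$ be the quaternion order $W(\FF_{q^2})[t]\langle j\rangle$, with $j^2=t$ and $jx=\bar xj$. It specializes to the maximal order of the division algebra over $F$ and over each $F_r$. It gives models over $R$ of all our groups. The model of $G'$ is smooth because $1$ is a trace in $\mathcal D$. Let $K$ be the group of integral points, a special maximal compact subgroup, and let $K_m$ be the kernel of reduction modulo $t^m$. The volume of $K$ depends only on $q$ and the type of the group.

Write $x_r\to x$ if the $x_r\in F_r$ are bounded and, for each $m$, agree with $x\in F$ modulo $t^m$ for large $r$. The same notion applies to points of affine $R[1/t]$-schemes. We use the following consequences of compactness and Hensel's lemma.
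\begin{itemize}
\item Bounded sequences have convergent subsequences.
\item If $u$ is smooth at $x$ and $y_r\to u(x)$, then $y_r=u(x_r)$ for large $r$, with $x_r\to x$.
\item A locally constant, compactly supported function $f$ over $F$ gives such functions $f_r$ over $F_r$ for large $r$. This operation commutes with integration along the fibers of a smooth map, for large $r$.
\item Along convergent sequences with regular limits, the degrees $[E_j:F]$, ellipticity and relative positions are eventually those of the limit.
\end{itemize}
For the last point, note that coprime factorizations and solutions of norm equations lift by smoothness, and pass to the limit by boundedness.

For $r$ large compared with $m$, there is an isomorphism
\begin{equation}\label{kazh}
\mathcal H(G'(F),K_m)\simeq\mathcal H(G'(F_r),K_m),\qquad f\mapsto f_r .
\end{equation}
The same holds for $G$, for Levi subgroups and for $\widetilde G'_2$ \cite{Ka,Ba,Ga22}. We recall the construction. Write the Cartan decomposition as $\bigsqcup_aKaK$, where $a$ runs through a semigroup of diagonal matrices with entries powers of $j$ or $\bar j$. The algebra is finitely presented, and is generated by $K/K_m$ and finitely many $a$. Its relations hold over $F_r$ for large $r$. The resulting homomorphism maps the double cosets in $KaK$ onto those in $KaK$. It is bijective, because their number $\vol(KaK)/\vol(K_maK_m)$ is the same over both fields.

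An irreducible $\pi$ over $F$ thus gives irreducible representations $\pi_r$ for large $r$. The isomorphism preserves the involution and the trace $f\mapsto f(1)$, hence the Plancherel measure. So it preserves temperedness, discrete series and formal degrees.

It also preserves the Jordan--H\"older factors of a given parabolically induced representation, for large $r$. Indeed, constant terms commute with $f\mapsto f_r$. Finitely many traces determine a semisimple module of given dimension. Finally, all subquotients have bounded level, because induction preserves depth.

Deligne \cite{De} identifies $W_F/I_F^u$ with $W_{F_r}/I_{F_r}^u$ for $r\ge u$, where $I^u$ is the upper ramification filtration. This respects class field theory, conductors and $L$-factors. We use one symbol for corresponding parameters. By \cite[\S6]{ABPS}, we have $(\delta_\psi)_r=\delta_\psi$ for large $r$.

\subsection{Formal degree and level}

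\begin{pro}\label{level}
For each $C$ there is an $m$ with the following property. For large $r$, every discrete series of $G(F_r)$ or $G'(F_r)$ with formal degree at most $C$ has a non-zero $K_m$-fixed vector.
\end{pro}

\begin{proof}
We first show that for each $m$ there is an $m'$ with $[K_m,K_m]\supset K_{m'}$ over $F_r$, for all large $r$. The group is simply connected, so its Lie algebra $\mathfrak g$ over $F$ has no coinvariants. Indeed, over $\bar F$ the root vectors and the coroots lie in the span of the $(\Ad g-1)\mathfrak g$, and together they span $\mathfrak g$. This is also true for $p=2$.

By Zariski density there are $g_1,\dots,g_N\in K_m$ with $\sum(\Ad g_i-1)\mathfrak g=\mathfrak g$. The map $(g_i,h_i)\mapsto((g_i),\prod[g_i,h_i])$ is then smooth at $((g_i),1)$. So every sequence $y_r\to1$ eventually lies in $[K_m,K_m]$, and the same holds along subsequences. This proves the claim.

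Let $I^+\supset K_1$ be a pro-$p$ Iwahori subgroup. An irreducible smooth representation of $I^+$ has dimension $p^i$, and is induced from a character of a subgroup of index $p^i$. It is therefore trivial on the $(i+1)$-st derived subgroup. Hence for each $i$ there is an $m(i)$ such that, for large $r$, all irreducible representations of dimension less than $p^i$ are trivial on $K_{m(i)}$.

Rescale the measure so that $\vol(I^+)=1$. By \cite[\S III.4]{SS},
\[
d(\pi)=\sum_\sigma(-1)^{\dim\sigma}\frac{\dim\pi^{U_\sigma}}{[P_\sigma:I^+]} .
\]
Here $\sigma$ runs through the faces of the alcove, $P_\sigma\supset I^+$ is the parahoric subgroup, and $U_\sigma$ is a suitable open normal subgroup of $P_\sigma$. The indices divide an integer $M$ independent of $r$. If $\pi^{K_{m(i)}}=0$, then $p^i$ divides each $\dim\pi^{U_\sigma}$. So $Md(\pi)$ is a positive multiple of $p^i$. It suffices to take $p^i>MC$.
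\end{proof}

\subsection{Characters on the elliptic set}
The next result replaces the local integrability of characters, which we do not assume.

\begin{pro}\label{indep}
The characters of the discrete series of $G'(F)$ are linearly independent on the elliptic set.
\end{pro}

\begin{proof}
Let $\Theta=\sum c_\pi\Theta_\pi$ be a non-trivial combination. By \cite{BDK} there is an $f$ with trace $\bar c_\pi$ on each $\pi$ and trace zero on the other tempered representations. Then $f_r$ has the same property over $F_r$, and $\Theta_r(f_r)=\sum|c_\pi|^2$. In characteristic $0$, the orbital integrals of $f_r$ equal $\overline{\Theta}_r$ at elliptic elements and vanish at the other regular elements \cite{Ar93}.

Let $f^\epsilon$ be the restriction of $f$ to the elliptic elements with $|\operatorname{disc}c(g)|\ge\epsilon$. It is locally constant. Choose a compact $K$-bi-invariant set $\Omega$ containing the support of $f$. By the Cartan decomposition,
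\begin{equation}\label{tail}
|\Theta_r(f_r-f_r^\epsilon)|\le C\sum_a\vol(KaK)\vol\{g\in\Omega_a\text{ elliptic}:|\operatorname{disc}c(g)|<\epsilon\},
\end{equation}
where $\Omega_a=\Omega_r\cap a\Omega_ra^{-1}$. Here and below, constants are independent of $r$, $a$ and $\epsilon$.

The set $\Omega_a$ is a union of boundedly many cosets of $K\cap aKa^{-1}$. So $\vol(KaK)\vol(\Omega_a)\le C$. We claim that the proportion of elliptic elements in $\Omega_a$ is at most $Cq^{-\beta|a|}$ for some $\beta>0$, where $|a|$ is the largest exponent in $a$.

Choose a simple root which is largest on $a$, and let $\GL_m(D)\times G'_{n-2m}$ be the corresponding Levi subgroup. Each $g\in\Omega_a$ is exponentially close in $|a|$ to a bounded block triangular matrix. Let $g_1\in M_m(D)$ be its first diagonal block. Each eigenvalue of $g_1$ is exponentially close to an eigenvalue of $g$, and the eigenvalues of $g_1$ form a Galois-stable set. So if $g$ is elliptic, then $g_1$ has eigenvalues $\alpha,\alpha'$ with $|\alpha\alpha'-1|$ exponentially small.

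The set $\Omega_a$ is stable under left multiplication by $\operatorname{diag}(z,1,z^{-1})$ for $z\in O_r^\times$. This multiplies $\alpha\alpha'$ by $z^2$. For $\xi<1$, the set of $z$ with $|z^2\alpha\alpha'-1|\le\xi$ lies in two discs of radius $\xi^{1/2}$. Averaging over $z$ proves the claim.

Thus the sum in \eqref{tail} converges uniformly in $r$ and $\epsilon$. Each term is at most $\vol(KaK)$ times the volume of $\{g\in\Omega_r:|\operatorname{disc}c(g)|<\epsilon\}$. For large $r$ this equals the corresponding volume over $F$, which tends to $0$ with $\epsilon$. Taking $\epsilon$ small and then $r$ large gives $\Theta(f^\epsilon)=\Theta_r(f_r^\epsilon)\ne0$.
\end{proof}

\section{Proof of Theorem \ref{main} in positive characteristic}\label{charp}

Let $\lambda(\pi)$ be the Genestier--Lafforgue parameter. It is compatible with parabolic induction \cite{GL}. For $\GL_m(D)$ it is the semisimplification of the usual parameter \cite{LH}. For tempered $\pi$ it is the semisimplification of a tempered parameter \cite{GHS}.

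\subsection{Construction of $L$-packets}

\begin{pro}\label{transfer}
Let $\pi$ be a discrete series of $G(F)$ or $G'(F)$. Then $\lambda(\pi)=\vp^\sms$ for a unique discrete $\vp$, and $\pi_r$ has parameter $\vp$ for all large $r$. Conversely, let $\vp$ be any discrete parameter. For large $r$, the map $\pi\mapsto\pi_r$ is a bijection from the discrete series with $\lambda(\pi)=\vp^\sms$ onto the packet of $\vp$ over $F_r$.
\end{pro}

\begin{proof}
We treat $G'$. For $G$ one uses (B) and (C) in place of parts (ii) and (iii) of the theorem.

Let $\vp_r$ be the parameter of $\pi_r$. The formal degree of $\pi_r$ is constant. So by (ii), the numbers
\[
|\gamma(0,\Ad\vp_r)|=q^{a(\Ad\vp_r)/2}\,|L(1,\Ad\vp_r)/L(0,\Ad\vp_r)|
\]
are bounded, where $a$ is the Artin conductor. The quotient of $L$-values is non-zero. It takes finitely many values, because an unramified character relating two self-dual irreducible representations of dimension $d$ has order dividing $2d$. So the conductors are bounded.

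The adjoint representation of $\SO_{2n+1}$ is faithful. Hence the $\vp_r$ are trivial on $I^u$ for a fixed $u$. There are finitely many discrete parameters over $F$ with this property. Let $\vp$ be one which equals $\vp_r$ for infinitely many $r$.

Take a raising $\vp\to\vp^+$. For these $r$, the representations $(\pi_r)^+$ have constant formal degree. By Proposition \ref{level} they have bounded level. There are finitely many discrete series of bounded level over $F$ \cite{Wa}. So, along a subsequence, $(\pi_r)^+=(\pi^+)_r$ for one discrete series $\pi^+$. By Section \ref{DK}, $\pi^+$ is a subquotient of $\tau\rtimes\pi$.

Repeat this step. For every iterated raising $\vp^+$, we find that $\lambda(\pi)+(\vp^+-\vp)^\sms$ is the Genestier--Lafforgue parameter of a discrete series. By \cite{GHS} and Lemma \ref{jordan}, we get $\lambda(\pi)=\vp^\sms$. This determines $\vp$, so $\vp_r=\vp$ for all large $r$.

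Conversely, fix a discrete $\vp$. The members of its packet over $F_r$ have formal degree independent of $r$, hence bounded level. For large $r$ they therefore come from a fixed finite set of discrete series over $F$. Apply the first assertion to each member of this set.
\end{proof}

Put $\cL(\pi)=\vp$, and extend $\cL$ as in Section \ref{constr}. Then $\cL(\pi)^\sms=\lambda(\pi)$ for every $\pi$. By Section \ref{DK}, the representations \eqref{induced} decompose as they do over $F_r$. So $|\Pi_\vp|=|A_\vp|$ for every $\vp\in\Phi(G')$. This proves surjectivity and \eqref{bij}. Parts (ii) and (iii) follow in the same way from the $p$-adic case.

\subsection{Character identities}
For large $r$, the action of $\widehat A_\vp$ over $F_r$ gives an action on $\Pi_\vp$. There are countably many discrete parameters, and finitely many possible actions for each. We may therefore pass to a subsequence along which each action is eventually constant. The limiting actions commute with raising. They satisfy (v), as one sees by choosing $g_r\to g$.

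Let $\gamma,\gamma'$ be as in (i). Choose test functions $f,f'$ of integral $1$, supported in neighborhoods of $\gamma,\gamma'$ on which the characters are constant. Since $c$ is smooth, we can arrange that $f\,dg$ and $f'dg'$ have the same push-forward under $c$. The same is then true of $f_r$ and $f'_r$ for large $r$. Over $F_r$, the two sides of (i) are the pullbacks of one function under $c$. So their integrals against $f_r$ and $f'_r$ agree. By \eqref{kazh}, these integrals are the two sides of (i) over $F$.

For \eqref{eigen}, choose such functions $f,f_j$ near $\gamma,\gamma_j$, all with the same push-forward. Take the supports small enough that two points in them with the same characteristic polynomial have the same relative position as the centers. By Section \ref{DK}, this remains true over $F_r$ for large $r$. Integrating \eqref{eigen} over $F_r$ gives
\[
\Theta^s_r(f_r)+\sum_j[E_j:F]\,\Theta^s_r(f_{j,r})=(2n+1-2\dim\vp_s)\,\Theta^s_r(f_r).
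\]
This is \eqref{eigen} at $\gamma$ over $F$.

Uniqueness in (iv) is proved as in the $p$-adic case, now using Proposition \ref{indep}. In particular, the actions depend neither on the fields $F_r$ nor on the subsequence. This completes the proof of Theorem \ref{main}. \qed

\section{The case of $\Sp_{1,1}$}\label{sp11}

\subsection{Multiplicities in restriction}
Over a $p$-adic field, our discrete packets for $n=2$ are those of \cite{Ch}. Indeed, restrict the character identity of \cite[Proposition 11.1]{CG} from $\GSp_4$ and $\GSp_{1,1}=\widetilde G'_2$ to the derived groups. This shows that Choiy's packet is the support of the transfer of the Gan--Takeda packet of $\Sp_4$. The latter is Arthur's packet by \cite{GT}.

\begin{pro}\label{mult}
Let $F$ be any non-archimedean local field. Let $\widetilde\pi$ be an irreducible representation of $\GSp_{1,1}$ whose restriction contains a discrete series $\pi\in\Pi_\vp$. The multiplicity of $\pi$ is $2^{k-1}$ if $k\ge1$ and $\vp$ contains the trivial character. Otherwise it is $2^k$.
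\end{pro}

\begin{proof}
In characteristic $0$ this is \cite[\S7]{Ch}. The first case is Case I-(b) there.

In any characteristic, the restriction is semisimple of finite length \cite{He}. The square of the multiplicity, times the number of distinct constituents, is the order of
\[
X(\widetilde\pi)=\{\chi:\widetilde\pi\otimes(\chi\circ\simi)\simeq\widetilde\pi\}.
\]
The number of constituents is given by Theorem \ref{main}(v). So it suffices to show, for large $r$, that $\pi_r\subset\widetilde\pi_r$ and $X(\widetilde\pi_r)=X(\widetilde\pi)$.

Let $\widetilde K_m$ be the congruence subgroups of $\GSp_{1,1}$. Choose $m$ with $\pi^{K_m}\ne0$. Then choose $m'$ so that $\widetilde K_{m'}$ fixes $\pi^{K_m}$ and centralizes a finite set of generators of $\mathcal H(G',K_m)$. The action of these generators on $\widetilde\pi^{K_m\widetilde K_{m'}}$ is transported by \eqref{kazh}. Hence $\pi_r\subset\widetilde\pi_r$.

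If $\chi\in X(\widetilde\pi_r)$, then the characters $1$ and $\chi\circ\simi$ of $\widetilde K_{m'}$ both occur in $\widetilde\pi_r$, so they intertwine. By the Cartan decomposition, they agree on the diagonal matrices in $\widetilde K_{m'}$. So $\chi$ is trivial on $1+t^{m'}O_r$. Twisting by such characters commutes with \eqref{kazh}.
\end{proof}

\subsection{An example}
Let $F=\FF_2((t))$, and let $\vp$ be a sum of five distinct characters of order at most two with trivial product. There are infinitely many such parameters. Here $k=2$ and $A_\vp$ is trivial.

The packet of $\Sp_4(F)$ has sixteen members, and that of $\Sp_{1,1}(F)$ is a single representation $\pi$. At matching regular elements, the sum of the sixteen characters is $-4\Theta_\pi$. The multiplicity of $\pi$ in a restriction from $\GSp_{1,1}$ is $2$ if one of the five characters is trivial, and $4$ otherwise.

\begin{thebibliography}{ABPS}
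\bibitem[Ar93]{Ar93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[Ar96]{Ar96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem[Ar13]{Ar13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AG+]{AG} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, \emph{The local Langlands correspondence for inner forms of $\SL_n$}, Res. Math. Sci. 3 (2016).
\bibitem[AP]{AP} A.-M. Aubert, R. Plymen, \emph{Plancherel measure for $\GL(n,F)$ and $\GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).
\bibitem[Ba]{Ba} A. I. Badulescu, \emph{Correspondance de Jacquet--Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'ENS 35 (2002).
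\bibitem[BDK]{BDK} J. Bernstein, P. Deligne, D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{On the formal degree conjecture for classical groups}, preprint, 2025.
\bibitem[CG]{CG} P.-S. Chan, W. T. Gan, \emph{The local Langlands conjecture for $\GSp(4)$ III: character identities}, J. Number Theory 146 (2015).
\bibitem[Ch]{Ch} K. Choiy, \emph{The local Langlands conjecture for the $p$-adic inner form of $\Sp_4$}, Int. Math. Res. Not. (2017).
\bibitem[De]{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu]{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.
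\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, Forum Math. Pi 12 (2024).
\bibitem[Ga15]{Ga15} R. Ganapathy, \emph{The local Langlands correspondence for $\GSp_4$ over local function fields}, Amer. J. Math. 137 (2015).
\bibitem[Ga22]{Ga22} R. Ganapathy, \emph{A Hecke algebra isomorphism over close local fields}, Pacific J. Math. 319 (2022).
\bibitem[GV]{GV} R. Ganapathy, S. Varma, \emph{On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu 16 (2017).
\bibitem[GT]{GT} T. Gee, O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
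\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[Ha]{Ha} M. Hanzer, \emph{$R$ groups for quaternionic Hermitian groups}, Glas. Mat. 39 (2004).
\bibitem[He]{He} G. Henniart, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques et de leurs sous-groupes distingu\'es cocompacts}, J. Algebra 236 (2001).
\bibitem[Hi]{Hi} K. Hiraga, \emph{On functoriality of Zelevinski involutions}, Compos. Math. 140 (2004).
\bibitem[HII]{HII} K. Hiraga, A. Ichino, T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), and correction, ibid.
\bibitem[Kal]{Kal} T. Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. 184 (2016).
\bibitem[Ka]{Ka} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).
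\bibitem[KV]{KV} D. Kazhdan, Y. Varshavsky, \emph{Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets}, arXiv:2503.00621.
\bibitem[Ko]{Ko} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.
\bibitem[Ma]{Ma} K. Masuzawa, \emph{Correspondence of discrete series representations of $\GSp_{2n}$ and its inner form}, arXiv:2606.04760.
\bibitem[Mo]{Mo} C. M\oe glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).
\bibitem[SS]{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Sh]{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
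\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Xu]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$}, Manuscripta Math. 154 (2017).
\end{thebibliography}

\end{document}
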